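\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\tr}{tr}

\title{On domain walls of planar spin glasses and minimal arborescences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the law of zero-temperature domain walls in the planar Edwards--Anderson
spin glass. On any finite plane graph, with Gaussian or any other symmetric unimodal
couplings, the wall between two faces is distributed as a branch of a minimal spanning
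arborescence of the dual graph. Its energy can be read from the greedy algorithm that
builds this arborescence. For two-sided exponential couplings, the wall is therefore
generated by the loop contracting random walk.

We deduce an exact formula for the ground-state energy of the square lattice, as a
convergent series over polyominoes with nonnegative terms. In the exponential case the
terms are rational and obey an explicit recurrence.
\end{abstract}

\section{Introduction and results}

Let $\Gamma$ be a finite connected graph drawn in the plane without crossings, whose
edges carry independent real random variables $J_e$, the \emph{couplings}. The
\emph{Edwards--Anderson spin glass}~\cite{EA} gives to an assignment $\sigma$ of signs
to the vertices of $\Gamma$ the energy
$$
\mathcal{H}(\sigma)=-\sum_{e=ij}J_e\,\sigma_i\sigma_j .
$$
A minimizer is a \emph{ground state}, and an edge $e=ij$ is \emph{satisfied} if
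$J_e\sigma_i\sigma_j>0$. We assume throughout that each $J_e$ is \emph{symmetric
unimodal}: it has an even density that is nonincreasing on $(0,\infty)$. The standard
example is the Gaussian law. Another is the \emph{Laplace law}, of density
$\frac12e^{-|t|}$.

Let $G=(V,E)$ be the dual graph of $\Gamma$, with its loops deleted (they are dual to
edges that every ground state satisfies). Given two distinct faces $u,v\in V$, change the
sign of the couplings along a path of $G$ from $u$ to $v$. The ground-state energy
changes by an amount $\Delta(u,v)$. The edges that are satisfied in exactly one of the
two ground states, each taken with its own couplings, form a path $\gamma(u,v)$ of $G$
from $u$ to $v$, called the \emph{domain wall}. When $\Gamma$ is a cylinder and $u,v$ are
its two ends, this is the usual comparison of periodic and antiperiodic boundary
conditions.

For a given sample these objects can be computed by a matching
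algorithm~\cite{BMRU,Barahona}, and they have been simulated extensively. At scale $n$
on the square lattice, the energy of the wall appears to be of order $n^{\theta}$ and its
length of order $n^{d_f}$, with $\theta=-0.2793(3)$ and $d_f=1.27319(9)$~\cite{KW}.
Walls also pass several numerical tests for being Schramm--Loewner
evolutions~\cite{AHHM,BLM}. Averaging exactly over the couplings is a different matter.
It has been done for the ground-state energy of chains and narrow strips with discrete
couplings~\cite{DVP,KNN}; see also~\cite{pmJ} for a numerically evaluated cluster
expansion with couplings $\pm1$. In the limit of infinitely broad disorder the model
reduces to a minimal spanning tree~\cite{NS,CMB}. For the two-dimensional model itself, to
our knowledge, no exact expression for the ground-state energy and no direct construction
of the law of the wall have been given. In this paper we give both.

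To state the results we need a second random object. By Khinchin's
theorem~\cite[V.9]{Feller}, $|J_e|$ has the law of $R_eU_e$, where $R_e>0$ and $U_e$ is an
independent uniform variable on $[0,1]$. An \emph{arc} is an oriented edge of $G$.
Independently for each $e$, we give its two arcs $h,\bar h$ the weights
\begin{equation}\label{eq:split}
\omega_h=R_eU_e,\qquad \omega_{\bar h}=R_e(1-U_e).
\end{equation}
For standard Gaussian couplings, $R_e$ is the norm of a standard Gaussian vector of
$\mathbb{R}^3$. For Laplace couplings, all arc weights are independent exponential
variables of mean one. An \emph{arborescence} with root $v$ is a spanning tree oriented
towards $v$. We let $\beta(u,v)$ be the path from $u$ to $v$ in the arborescence with
root $v$ of minimal weight, and we call it a \emph{branch}.

Minimal arborescences are found by the greedy algorithm of Chu, Liu, Edmonds and
Bock~\cite{CL,Edmonds,Bock}, which builds subsets of $V$ called \emph{clusters}. The
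first clusters are the singletons. When a cluster $C\neq V$ is created, the lightest arc
leaving it is declared its \emph{exit arc}. The current weight of that arc is the
\emph{lifetime} $L(C)$, and it is subtracted from the weights of all arcs leaving $C$.
Whenever the exit arcs of some current clusters form a directed cycle of clusters, these
are replaced by their union, which is a new cluster. We put $L(C)=0$ for all other sets
$C$. The outcome does not depend on the order of the mergers (see~\cite{RS}), so $L(C)$
is a function of the arcs that start in $C$ only.

\begin{thm}\label{thm:wall}
For any finite connected plane graph, any independent symmetric unimodal couplings and
any two distinct faces $u,v$, we have the identity in law
$$
\Big(\gamma(u,v),\ \tfrac12|\Delta(u,v)|\Big)
\ \overset{d}{=}\
\Big(\beta(u,v),\ \sum_{C:\ u\in C,\ v\notin C}L(C)\Big).
$$
\end{thm}

By symmetry the sign of $\Delta(u,v)$ is uniform and independent of the pair on the left.
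For Laplace couplings the right-hand side is produced by the \emph{loop contracting
random walk} of Ray and Sen~\cite{RS}. Run a simple random walk on $G$ from $u$, contract
each loop to a single vertex as soon as it closes, and stop at $v$. Then undo the
contractions, following each loop in its own direction from the point of entry to the
point of exit. The resulting path has exactly the law of the domain wall. Given the walk,
half the absolute value of the energy is a sum of independent exponential variables, whose
rates are the degrees of the successive contracted vertices that contain $u$.

The same clusters determine the mean ground-state energy. We write $\ell(C)=\EE L(C)$.

\begin{thm}\label{thm:energy}
Suppose moreover that the couplings are integrable, and let $v$ be the outer face. Then
$$
\EE\min_\sigma\mathcal{H}(\sigma)=-\sum_{e\in\Gamma}\EE|J_e|+\sum_{C\subseteq V\setminus\{v\}}\ell(C).
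$$
For Laplace couplings, the numbers $\ell(C)$ with $\emptyset\ne C\subsetneq V$ are given by
\begin{equation}\label{eq:rec}
e(C,V\setminus C)\,\ell(C)=\mathbf{1}_{|C|=1}
+\sum_{m\geq2}\frac1m\sum_{(C_1,\dots,C_m)}\ \prod_{i=1}^m\ell(C_i)\,e(C_i,C_{i+1}).
\end{equation}
Here $e(\cdot,\cdot)$ counts the edges of $G$ between two sets, the inner sum is over
ordered partitions of $C$ into nonempty parts, and $C_{m+1}=C_1$.
\end{thm}

On the square lattice a cluster of bounded faces is a \emph{polyomino}, that is, a finite
edge-connected set of unit squares. For identically distributed couplings $\ell(C)$ depends
only on its shape. Let $\mathcal{P}$ be the set of polyominoes up to translation.

\begin{thm}\label{thm:lattice}
Take i.i.d.\ symmetric unimodal couplings on $\mathbb{Z}^2$ with $\mu=\EE|J_e|<\infty$.
The mean ground-state energy per spin of an $n\times n$ box converges to
$$
e_\infty=-2\mu+\sum_{C\in\mathcal{P}}\ell(C).
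$$
The terms are nonnegative, and those with $|C|\geq k$ sum to at most $\mu/\sqrt{k}$.
\end{thm}

For Laplace couplings, grouping the terms of~\eqref{eq:rec} by area gives
$$
e_\infty=-2+\frac14+\frac1{48}+\frac1{256}+\frac{11}{3840}+\cdots .
$$

The clusters are local and do not depend on the boundary of the sample, in contrast
with the ground state. As an illustration, we obtain monotonicity properties that are not
apparent from the definition of the spin glass.

\begin{cor}\label{cor:mono}
Let $\Omega\subseteq\Omega'$ be rectangles of $\mathbb{Z}^2$ and let $u$ be a unit square
of $\Omega$. In each rectangle consider the wall from $u$ to the outer face. The absolute
value of its energy is stochastically larger in $\Omega'$ than in $\Omega$. Moreover, let
$\eta$ be a dual path from $u$ that stays in $\Omega$ until its last step, which leaves
$\Omega'$. Then the probability that the wall equals $\eta$ is at least as large in
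$\Omega'$ as in $\Omega$.
\end{cor}

Let us also say what is not proved here. Our identities hold in law, and they do not
give the ground state of a prescribed sample. We do not sum the series for $e_\infty$ in
closed form. We neither compute $\theta$ and $d_f$ nor prove that they exist, and we do
not decide whether walls are conformally invariant. Theorem~\ref{thm:wall} shows that each
of these questions on walls is equivalent to the same question on minimal arborescences.

\section{Proof of Theorem~\ref{thm:wall}}

\subsection{Classical facts and notation}\label{sec:tools}

Planarity is used only in the next paragraph. After it, $G=(V,E)$ may be any finite
connected graph without loops, with multiple edges allowed. We write $h^-$ for the tail of an
arc $h$. The minimizers considered below are almost surely unique.

\medskip
\noindent{\bf Joins.}
For $T\subseteq V$ of even size, a \emph{$T$-join} is a set of edges whose vertices of odd
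degree are exactly those of $T$. Given weights $w_e>0$, let $F(T)$ be the $T$-join of
minimal weight and let $\tau(T)$ be that weight. Take $w_e=|J_e|$, and let $T_0$ be the
set of faces of $\Gamma$ incident in $G$ to an odd number of negative couplings. The sets
of unsatisfied edges of spin configurations are exactly the $T_0$-joins~\cite{BMRU,Barahona}.
Therefore
\begin{equation}\label{eq:dual}
\min\mathcal{H}=-\sum_{e\in\Gamma}|J_e|+2\tau(T_0).
\end{equation}
The signs of the couplings are uniform and $G$ is connected, so $T_0$ is a uniform even
subset of $V$, independent of $w$. Changing signs along a path from $u$ to $v$ replaces
$T_0$ by $T_0\sd\{u,v\}$.

It is more symmetric to work with odd sets. In the \emph{join model}, $T$ is a uniform odd
subset of $V$, the weights $w_e=R_eU_e$ are independent of each other and of $T$, and
$$
\lambda(p)=\tau(T\sd\{p\}),\qquad \pi(u,v)=F(T\sd\{u\})\sd F(T\sd\{v\}).
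$$
The set $\pi(u,v)$ contains no cycle, since switching along such a cycle would change the
weights of the two minimal joins by opposite amounts. It is thus a path from $u$ to $v$.
Taking $T=T_0\sd\{v\}$ we get
\begin{equation}\label{eq:translate}
\gamma(u,v)=\pi(u,v),\qquad \Delta(u,v)=2\big(\lambda(u)-\lambda(v)\big).
\end{equation}

\noindent{\bf Arborescences.}
For nonempty $S\subseteq V$, an \emph{$S$-forest} is a set of arcs without directed cycle,
with one arc starting from each vertex outside $S$ and none starting from $S$. Let $M(S)$
be the minimal weight of an $S$-forest. The output of the greedy algorithm is as follows.

\begin{prop}[\cite{CL,Edmonds,Bock,Fulkerson}]\label{prop:CLE}
We have $M(S)=\sum_{C\cap S=\emptyset}L(C)$. The minimal $S$-forest is obtained by taking,
for each cluster $C$ that is maximal among those disjoint from $S$, the exit arc of $C$ and
the minimal arborescence of $C$ rooted at the tail of that arc.
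\end{prop}

In the \emph{arborescence model}, the weights are given by~\eqref{eq:split}, and
$$
\lambda(p)=M(\{p\}),\qquad \pi(u,v)=\beta(u,v).
$$
We identify a path with its set of edges. The core of the paper is the next statement.

\begin{prop}\label{prop:main}
For any $G$, any laws of the $R_e$ and any $u\neq v$, the pair
$\big((\lambda(p)-\lambda(v))_{p\in V},\ \pi(u,v)\big)$ has the same law in the join model
and in the arborescence model.
\end{prop}

\subsection{The decomposition equations, a change of variables, and proof of
Theorem~\ref{thm:wall}}\label{sec:main}

We first treat the \emph{exponential case}, in which $R_e$ has density
$\alpha_e^2re^{-\alpha_er}$ for some $\alpha_e>0$. Then $w_e$ is exponential of rate
$\alpha_e$, and the two arcs of $e$ have independent exponential weights of that rate. We
put $\alpha_h=\alpha_e$ for both arcs $h$ of $e$. The plan is to decompose subgraphs
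labelled by $\lambda$ in each model, and to compare the resulting equations.

A \emph{piece} is a connected subgraph $H$ of $G$, with at least one vertex and not
necessarily induced. It carries its weights and, in the join model, an odd set
$T\subseteq V(H)$. Let $\lambda_H$ and $\pi_H$ be defined as above, inside $H$.

We define recursively the \emph{assembled} pieces, each with an \emph{age} function $a$ on
its vertices. An operation starts from vertex-disjoint assembled pieces $H_1,\dots,H_m$,
with ages $a_1,\dots,a_m$, and from \emph{delays} $s_1,\dots,s_m>0$. It puts $a=a_i+s_i$
on $H_i$ and adds some new edges. The join model has two operations.
\begin{itemize}
\item \emph{Star}, for $m\geq0$. Add a new vertex $c$, with $a(c)=0$, and one edge from
$c$ to each $H_i$. The set $T$ is the union of the $T_i$, together with $c$ if $m$ is even.
\item \emph{Odd ring}, for odd $m\geq1$. Add $m$ new edges, the $i$th joining $H_i$ to
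$H_{i+1}$ cyclically. The set $T$ is the union of the $T_i$.
\end{itemize}
In both we require that $w_e=a(p)+a(p')$ for each new edge $e=pp'$. The arborescence model
has three operations. Call an arc $h$ \emph{tight} if $\omega_h=a(h^-)$.
\begin{itemize}
\item \emph{Vertex}, for $m=0$. Take a single vertex, of age $0$.
\item \emph{Link}, for $m=2$. Add one edge between $H_1$ and $H_2$, with both arcs tight.
\item \emph{Directed ring}, for $m\geq1$. Add $m$ distinct new edges, the $i$th carrying an
arc $h_i$ from $H_i$ to $H_{i+1}$ cyclically. We require that $h_i$ is tight and that
$\omega_{\bar h_i}>a(\bar h_i^-)$.
\end{itemize}
A ring with $m=1$ adds an edge that is not in $H_1$ but has both ends in it. The join
operations are a generic form of the blossoms of Edmonds and Johnson~\cite{EJ}, organized
by the levels of $\lambda$ as in Seb\H{o}'s structure theorem~\cite{Sebo}. We prove directly
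what we need.

\begin{lemma}\label{lem:structure}
Almost surely, the following hold.
\begin{itemize}
\item[(i)] On an assembled piece $H$, the function $\lambda_H+a$ is constant. The ages and
the last operation, including its delays, are determined by the piece.
\item[(ii)] If $u,v$ lie in the same $H_i$, then $\pi_H(u,v)=\pi_{H_i}(u,v)$. Otherwise
$\pi_H(u,v)$ goes through the centre of the star, along the side of the odd ring that has
an even number of new edges, across the link, or along the orientation of the directed ring.
In each $H_i$ that it meets, it follows $\pi_{H_i}$ from its entry point to its exit point.
\item[(iii)] In the arborescence model every piece is assembled.
\end{itemize}
\end{lemma}

The analogue of (iii) for joins will come out of the computation.

We now introduce generating functions. They are formal power series in variables $x_h$
indexed by arcs. Their coefficients are real polynomials in variables $y_p$ ($p\in V$) and
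$z_e,q_e$ ($e\in E$), subject to $y_p^2=z_e^2=0$. We write $y^A=\prod_{p\in A}y_p$, and
similarly for $z$ and $q$. The symbols $\partial_h$, $\nabla f$ and $f''$ denote partial
derivatives, gradient and Hessian in $x$. For an assembled piece $H$ and $s\geq0$ let
$$
X_s=\exp\Big(\sum_{h:\ h^-\in V(H)}x_h\,e^{-\alpha_h(a(h^-)+s)}\Big),
$$
the sum being over arcs of $G$. In the join model put
$$
\EE_H[f]=2^{-|V(H)|}\sum_{T\subseteq V(H)\text{ odd}}\EE\big[f\,\mathbf{1}_{H\text{ assembled}}\big],
$$
and define a series $\Phi$ and a matrix $K$, indexed by arcs, by summing over connected subgraphs:
\begin{align*}
\Phi&=\sum_H y^{V(H)}z^{E(H)}\ \EE_H\Big[\int_0^\infty(X_s-1)\,ds\Big],\\
K_{hk}&=\sum_{H\ni h^-,k^-} y^{V(H)}z^{E(H)}\
\EE_H\Big[q^{\pi_H(h^-,k^-)}\int_0^\infty\partial_h\partial_kX_s\,ds\Big].
\end{align*}
The integrals converge coefficientwise. In the arborescence model, let $\hat\Phi$ and
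$\hat K$ be given by the same formulas with $\EE_H=\EE$.

Let $\Lambda$ be the diagonal matrix of the $\alpha_h$. Let $Q$ and $\tQ$ be the symmetric
matrices whose only nonzero entries are $Q_{h\bar h}=\alpha_ez_e$ and
$\tQ_{h\bar h}=q_e\alpha_ez_e$, for $h$ an arc of $e$. Both commute with $\Lambda$. Put
$$
\NN=\sum_h\alpha_hx_h\partial_h,\qquad W(x)=\sum_{p\in V}y_p\exp\Big(\sum_{h:\ h^-=p}x_h\Big),
\qquad \xi=x+Q\nabla\Phi,
$$
and
\begin{align*}
B&=Q\Phi'', & g&=(I-B^2)^{-1}Q, & P&=\tQ K,\\
\hat B&=Q\hat\Phi'', & \hat g&=(I-\hat B)^{-1}Q, & \hat P&=\tQ\hat K.
\end{align*}
The matrices $g$ and $\hat g$ are symmetric. The ideal generated by the $y_p$ is nilpotent.
Hence all inverses and substitutions below are given by finite expansions, and
$x\mapsto\xi$ is an invertible change of variables. Consider the two expressions
\begin{align*}
\cE(\Phi)&=\NN\Phi-\tfrac12W(\xi)-\sum_{m\text{ odd}}\tfrac1m\tr B^m,\\
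\hat\cE(\hat\Phi)&=\NN\hat\Phi-W-\tfrac12\nabla\hat\Phi\cdot\Lambda Q\nabla\hat\Phi
-\sum_{m\geq1}\tfrac1m\tr\hat B^m,
\end{align*}
and their linearizations with respect to $\Phi$ and $\hat\Phi$, which are the operators
\begin{align*}
\cD f&=\NN f-\tfrac12\nabla W(\xi)\cdot Q\nabla f-\sum_{i,j}g_{ij}\partial_i\partial_jf,\\
\hat\cD f&=\NN f-\nabla\hat\Phi\cdot\Lambda Q\nabla f-\sum_{i,j}\hat g_{ij}\partial_i\partial_jf.
\end{align*}
They act on matrices entry by entry. Decomposing by the last operation gives:

\begin{lemma}\label{lem:equations}
The series $\cE(\Phi)$ and $\hat\cE(\hat\Phi)$ do not depend on $x$. Moreover
\begin{align}
\cD K+\Lambda K+K\Lambda&=\tfrac12(I+K\tQ)\,W''(\xi)\,(I+\tQ K)
+2\sum_{i,j}g_{ij}\,\partial_iK\,P(I-P^2)^{-1}\tQ\,\partial_jK,\label{eq:K}\\
\hat\cD\hat K+\Lambda\hat K+\hat K\Lambda&=W''+\hat K\Lambda\tQ\hat K
+\sum_{i,j}\hat g_{ij}\,\partial_i\hat K\,(I-\hat P)^{-1}\tQ\,\partial_j\hat K.\label{eq:Khat}
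\end{align}
\end{lemma}

The two systems are the same up to a change of variables and of unknowns:

\begin{lemma}\label{lem:rotation}
We have $\hat K(\xi)=2K(x)\big(I+\tQ K(x)\big)^{-1}$.
\end{lemma}

\begin{rem}
The last sum in $\hat\cE$ is $-\log\det(I-Q\hat\Phi'')$, so $\hat\Phi$ solves an equation
of Monge--Amp\`ere type. The last sum in $\cE$ is
$\frac12\log\det\big((I+B)(I-B)^{-1}\big)$. Passing from one form to the other by rotating
the graph of the gradient is a known device for such equations, going back to Lewy;
see~\cite{Warren}.
\end{rem}

The three lemmas are proved in Sections~\ref{sec:rem1} and~\ref{sec:rem2}. We first use them.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We begin with the exponential case. Replace each edge $e$ by two parallel edges of rate
$\alpha_e/2$. A minimizer uses only the lighter of two parallel edges or arcs, so in both
models this preserves the joint law of $\lambda$ and of the path, projected to $G$. We may
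thus assume that $G$ has no bridge.

Extract the coefficient of $y^Vz^E$ in Lemma~\ref{lem:rotation}. In the Taylor expansion of
$\hat K(x+Q\nabla\Phi)$, every term other than $\hat K(x)$ describes vertex-disjoint
pieces attached to a central piece by one edge each. In the expansion
$K-K\tQ K+\cdots$, every term other than $K$ describes a chain of vertex-disjoint pieces
joined by single edges. All these graphs have a bridge. Hence
$[y^Vz^E]\hat K=2[y^Vz^E]K$.

Choose arcs $h,k$ with $h^-=u$ and $k^-=v$. Since $\frac{d}{ds}X_s=-\NN X_s$, we have
\begin{equation}\label{eq:euler}
\NN\int_0^\infty(X_s-1)\,ds=X_0-1,\qquad
(\NN+\alpha_h+\alpha_k)\int_0^\infty\partial_h\partial_kX_s\,ds=\partial_h\partial_kX_0 .
\end{equation}
It follows that $q^{\pi(u,v)}\partial_h\partial_kX_0$ has the same integral under $\EE$ in
the arborescence model as under $2\EE_G$ in the join model. Note that $2\EE_G$ is
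expectation over a uniform odd $T$ and over the weights, restricted to the event that $G$
is assembled.

The coefficients in $q$ specify the path. The coefficients in $x$ give all mixed moments of
the bounded variables $e^{-\alpha_ia(i^-)}$, under the measure weighted by the positive
function $e^{-\alpha_ha(u)-\alpha_ka(v)}$. These moments determine the measure. So the law
of $(a,\pi(u,v))$ in the arborescence model equals its restricted law in the join model.
The former has mass one by Lemma~\ref{lem:structure}(iii). Thus $G$ is almost surely
assembled in the join model too, and Lemma~\ref{lem:structure}(i) concludes the exponential case.

For the general case, fix a bounded continuous function of the pair in the statement. Let
$\psi(r)$ be the difference between its expectations in the two models when $(R_e)$ is
equal to a deterministic $r\in(0,\infty)^E$. For each $r$ the minimizers are almost surely
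unique, so $\psi$ is continuous by dominated convergence. The exponential case says that
$$
\int\psi(r)\prod_er_ee^{-\alpha_er_e}\,dr=0\qquad\text{for all }\alpha\in(0,\infty)^E.
$$
By injectivity of the Laplace transform, $\psi=0$. It remains to integrate over the law of $(R_e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Put $D=|\lambda(u)-\lambda(v)|$ in the join model and $b=M(\{v\})-M(\{u,v\})$ in the
arborescence model. Add to $G$ a new edge $f$ between $u$ and $v$, with exponential weights of
rate $\alpha$.

In the join model, the new value of $\lambda(v)$ is $\min(\lambda(v),\lambda(u)+w_f)$, and
symmetrically for $u$. If $w_f>D$, the two minimal joins are unchanged and so is the path.
If $w_f<D$, they differ by $f$ only. In the arborescence model, let $\omega$ be the weight of the new arc from
$u$ to $v$. The best arborescence with root $v$ that uses this arc has weight
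$\omega+M(\{u,v\})$. So the branch is unchanged if $\omega>b$, and equals $\{f\}$ if $\omega<b$.

Proposition~\ref{prop:main} for the enlarged graph therefore gives, for each path $\eta$ of $G$
and each $\alpha>0$,
$$
\EE\big[e^{-\alpha D}\,\mathbf{1}_{\pi(u,v)=\eta}\big]=\EE\big[e^{-\alpha b}\,\mathbf{1}_{\beta(u,v)=\eta}\big],
$$
where the left-hand side refers to the join model on $G$. Hence, on any graph,
\begin{equation}\label{eq:Db}
(\pi(u,v),D)\overset{d}{=}(\beta(u,v),b).
\end{equation}
By Proposition~\ref{prop:CLE}, $b$ is the sum of $L(C)$ over the sets $C$ that contain $u$ and
not $v$. The theorem follows from~\eqref{eq:translate}.
\end{proof}

\subsection{Remaining proofs, I: the decomposition}\label{sec:rem1}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Fix an assembly of $H$. Each piece $Z$ used as an input at some stage has a delay $s_Z$.
Let $t$ be the sum of all these delays. By construction $a(p)=\sum_{Z\ni p}s_Z$.

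Consider an edge $e=pp'$ and the operation that adds it. At that moment
$w_e=a(p)+a(p')$ in the join model, and $\omega_h\geq a(h^-)$ for both arcs of $e$ in the
arborescence model. Any piece delayed afterwards contains both ends of $e$ or neither.
Therefore
$$
w_e\geq\sum_{Z:\ e\text{ has exactly one end in }Z}s_Z,
\qquad\qquad \omega_h\geq\sum_{Z:\ h\text{ leaves }Z}s_Z .
$$
In the join model each $Z$ contains an odd number of vertices of $T$. So a
$(T\sd\{p\})$-join has an edge leaving every $Z$ that does not contain $p$. An
arborescence with root $p$ has an arc leaving every such $Z$. In both models we obtain
$\lambda_H(p)\geq t-a(p)$.

We show by induction that this bound is attained. Select new edges of the last operation as follows.
\begin{itemize}
\item In a star, select all of them, except the one leading to the piece that contains $p$ if $p\neq c$.
\item In an odd ring, select those that form a perfect matching of the $m-1$ pieces not containing $p$.
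\item In a link or a directed ring, select the new tight arc leaving each piece not containing $p$.
\end{itemize}
Let $p_i=p$ if $p\in H_i$. Otherwise let $p_i$ be the end in $H_i$ of the selected edge, or the
tail in $H_i$ of the selected arc. Complete the selection by the minimal
$(T_i\sd\{p_i\})$-join, or the minimal arborescence with root $p_i$, in each $H_i$. The
result is a $(T\sd\{p\})$-join or an arborescence with root $p$; at the centre of a star the
parity is right because $c\in T$ exactly when $m$ is even. If $t_i$ is the total delay inside
$H_i$, the part in $H_i$ weighs $t_i-a_i(p_i)=t_i+s_i-a(p_i)$. The selected edges or arcs cancel all
the terms $a(p_i)$ with $p\notin H_i$, and $a(c)=0$. So the total weight is $t-a(p)$.

Thus $\lambda_H+a=t$, and by uniqueness the objects just built are the minimizers.
Statement (ii) can be read from them. For an odd ring, note that the matchings of an odd cycle
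that miss two different vertices differ exactly on the path of even length between these vertices.

To finish (i), we may assume that $H$ has an edge. Define the slack of an edge to be
$w_e-a(p)-a(p')$, or the minimum of $\omega_h-a(h^-)$ over its two arcs. It is zero on the
new edges of the last operation and negative on all other edges of $H$. Now $a$ is determined by
$\lambda_H$ up to a constant, and this constant is fixed by the fact that the largest slack is zero. The
ages then determine the new edges, the tight arcs among them, and the centre if there is one, as it is
the only vertex of age $0$. The $H_i$ are the remaining components. Their ages are
determined by induction, hence so are the delays.

For (iii), we maintain a family of vertex-disjoint assembled pieces of $H$ covering $V(H)$,
starting from the singletons. Call an arc of $H$ unused if its edge is in none of these
pieces. We maintain the property that $\omega_h>a(h^-)$ for every unused arc. As long as there
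is an unused arc, each piece contains the tail of one, since $H$ is connected. Let each piece
select, among the unused arcs starting in it, the one that minimizes $\omega_h-a(h^-)$. There
are almost surely no ties, since $a$ is one of finitely many linear functions of the weights of
used arcs. The selected arcs contain a directed cycle of pieces. Give each piece of this cycle its minimum as
a delay. This defines a link if the cycle consists of two opposite arcs, and a directed ring
otherwise. The property is preserved and at least one more edge is used, so the process ends with $H$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:equations}]
By~\eqref{eq:euler}, $\NN\Phi$ is the generating function of $\EE_H[X_0]$, up to a term
independent of $x$. Similarly $(\NN K+\Lambda K+K\Lambda)_{hk}$ is the generating function of
$\EE_H[q^{\pi_H(h^-,k^-)}\partial_h\partial_kX_0]$. The same holds with hats. By
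Lemma~\ref{lem:structure}(i), different last operations give disjoint events, and we sum over them.

Fix the pieces $H_i$ and the new edges, and condition on the weights inside the $H_i$. There
are $m$ new weights subject to an equality, and they form an affine function of
$(s_1,\dots,s_m)\in(0,\infty)^m$. Its Jacobian is $1$, except for an odd ring, where the linear part
$(s_i)\mapsto(s_i+s_{i+1})$ has determinant $2$. A new edge $e=pp'$ contributes the factor
$$
\alpha_e\,e^{-\alpha_ea(p)}\,e^{-\alpha_ea(p')}.
$$
In the join model this is the density of $w_e$. In a directed ring it is the density of the
tight arc times the probability of the inequality on the opposite arc. For a link both arcs
contribute a density, which gives one more factor $\alpha_e$.

The series $X_0$ of $H$ is the product of the series $X_{s_i}$ of the $H_i$, times the exponential
that appears in $W$ if there is a new vertex. Multiplying $X_{s_i}$ by
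$e^{-\alpha_ha(h^-)}$ amounts to applying $\partial_h$. After integration over the delays, each piece
is therefore represented by $\Phi$ or $\hat\Phi$, differentiated once for each end of a new edge
in it, and each new edge by an entry of $Q$. The relations $y_p^2=z_e^2=0$ remove exactly the terms
in which a vertex or an edge is used twice.

Stars thus contribute $\frac12W(x+Q\nabla\Phi)$, where $\frac12$ is the factor of the centre in
$2^{-|V(H)|}$. The trace of $B^m$ counts each unoriented ring $2m$ times, so with the Jacobian odd
rings contribute $\frac1m\tr B^m$. In the other model, vertices contribute $W$, links contribute
$\frac12\nabla\hat\Phi\cdot\Lambda Q\nabla\hat\Phi$, and directed rings contribute
$\frac1m\tr\hat B^m$. This proves the first assertion.

For~\eqref{eq:K} and~\eqref{eq:Khat} we use Lemma~\ref{lem:structure}(ii). A piece met by the path
is now represented by an entry of $K$ or $\hat K$, and a new edge on the path by an entry of $\tQ$.
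If $h^-$ and $k^-$ are in the same $H_i$, one occurrence of $\Phi$ in the above contributions is
replaced by $K_{hk}$. These terms sum to $(\NN-\cD)K_{hk}$, and likewise with hats. The other
cases are the following.
\begin{itemize}
\item In a star, each end of the path is either the centre, or lies in a piece that the path joins to
the centre by a new edge. This gives $\frac12(I+K\tQ)W''(\xi)(I+\tQ K)$.
\item A single vertex gives $W''$, and a link gives $\hat K\Lambda\tQ\hat K$.
\item In a ring, the two pieces containing $h^-$ and $k^-$ are joined by two sides. Suppose that the
side followed by the path has $r$ intermediate pieces, and the other side $r'$. These rings are counted,
once each and without the Jacobian, by
$$
\sum_{i,j}(B^{r'}Q)_{ij}\ \partial_iK\ P^r\tQ\ \partial_jK,
$$
or by the same expression with hats. In an odd ring $r$ is odd, $r'$ is even and the Jacobian is $2$.
In a directed ring $r,r'\geq0$ are arbitrary and the Jacobian is $1$.
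\end{itemize}
Summing over $r$ and $r'$ gives the last terms of~\eqref{eq:K} and~\eqref{eq:Khat}.
\end{proof}

\subsection{Remaining proofs, II: Lemma~\ref{lem:rotation}}\label{sec:rem2}

\noindent{\bf The scalar equation.}
Define a series $\Psi$ by
$$
\Psi(\xi)=2\Phi+\nabla\Phi\cdot Q\nabla\Phi ,
$$
where the right-hand side is evaluated at $x$. The Jacobian matrix of $x\mapsto\xi$ is $I+B$.
Differentiating once and then twice gives
\begin{equation}\label{eq:cayley}
\nabla\Psi(\xi)=2\nabla\Phi,\qquad I-Q\Psi''(\xi)=(I-B)(I+B)^{-1}.
\end{equation}
From the first identity,
$$
(\NN\Psi)(\xi)=\Lambda\xi\cdot2\nabla\Phi=2\NN\Phi+\tfrac12\big(\nabla\Psi\cdot\Lambda Q\nabla\Psi\big)(\xi).
$$
From the second, taking the trace of the logarithm,
$$
\sum_{m\geq1}\tfrac1m\tr\big(Q\Psi''(\xi)\big)^m=2\sum_{m\text{ odd}}\tfrac1m\tr B^m .
$$
Together these give
\begin{equation}\label{eq:intertwine}
\hat\cE(\Psi)(\xi)=2\,\cE(\Phi)(x).
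\end{equation}
So $\hat\cE(\Psi)$ does not depend on $x$. This property determines the gradient of a series in the
ideal of the $y_p$, by induction on the degree in $(y,z)$. Indeed each nonlinear term of $\hat\cE$
carries a factor $z_e$ and involves only derivatives, while $\NN$ is invertible on series without
constant term in $x$. Hence $\nabla\Psi=\nabla\hat\Phi$.

\medskip
\noindent{\bf The linearized operators.}
The computation of~\eqref{eq:intertwine} is valid for any $\Phi$ in the ideal of the $y_p$. Let $f$
be in this ideal, define $\hat f$ by $\hat f(\xi)=f(x)$, and replace $\Phi$ by $\Phi+\varepsilon f$ with
$\varepsilon^2=0$. Then $\xi$ becomes $\xi+\varepsilon Q\nabla f$, and by~\eqref{eq:cayley} $\Psi$
becomes $\Psi+2\varepsilon\hat f$. The variation of $\xi$ does not contribute
to~\eqref{eq:intertwine}, because $\hat\cE(\Psi)$ is constant. We obtain
\begin{equation}\label{eq:DD}
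(\hat\cD\hat f)(\xi)=(\cD f)(x).
\end{equation}
Moreover $Q(I+B)^{\mathsf T}=(I+B)Q$, so~\eqref{eq:cayley} gives
\begin{equation}\label{eq:gg}
\hat g(\xi)=(I+B)(I-B)^{-1}Q=(I+B)\,g\,(I+B)^{\mathsf T}.
\end{equation}
By the chain rule, contracting two $\xi$-derivatives with $\hat g(\xi)$ is thus the same as
contracting two $x$-derivatives with $g$.

\medskip
\noindent{\bf The matrix equation.}
Equation~\eqref{eq:Khat} has only one solution with entries in the ideal of the $y_p$. This follows
again by induction on the degree, since $\NN+\alpha_h+\alpha_k$ is invertible. Put
$Y=2K(I+P)^{-1}$. By~\eqref{eq:DD} and~\eqref{eq:gg}, it suffices to show that
\begin{equation}\label{eq:goal}
\cD Y+\big(\Lambda Y+Y\Lambda-Y\Lambda\tQ Y\big)
=W''(\xi)+\sum_{i,j}g_{ij}\,\partial_iY\,(I-\tQ Y)^{-1}\tQ\,\partial_jY .
\end{equation}
Let $A=(I+K\tQ)^{-1}$ and $A'=(I+P)^{-1}$. Then
$$
Y=2KA'=2AK,\qquad \tQ A=A'\tQ,\qquad \partial_iY=2A\,\partial_iK\,A',\qquad I-\tQ Y=(I-P)A'.
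$$
The operator $\cD$ is a derivation minus $\sum g_{ij}\partial_i\partial_j$, and $g$ is symmetric. Hence
$$
\cD Y=2A\Big(\cD K+2\sum_{i,j}g_{ij}\,\partial_iK\,A'\tQ\,\partial_jK\Big)A'.
$$
Since $\Lambda$ commutes with $\tQ$,
$$
\Lambda Y+Y\Lambda-Y\Lambda\tQ Y
=2A\Big((I+K\tQ)\Lambda K+K\Lambda(I+\tQ K)-2K\Lambda\tQ K\Big)A'
=2A(\Lambda K+K\Lambda)A'.
$$
Add these two identities, and use~\eqref{eq:K} together with
$A'+P(I-P^2)^{-1}=(I-P^2)^{-1}$. The left-hand side of~\eqref{eq:goal} becomes
$$
W''(\xi)+4\sum_{i,j}g_{ij}\,A\,\partial_iK\,(I-P^2)^{-1}\tQ\,\partial_jK\,A'.
$$
This is also the right-hand side, because
$A'(I-\tQ Y)^{-1}\tQ A=(I-P)^{-1}A'\tQ=(I-P^2)^{-1}\tQ$. The lemma is proved. \qed

\section{Sums over clusters (proof of Theorems~\ref{thm:energy} and~\ref{thm:lattice})}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We claim that on any graph, for a uniform even set $T_0$ and any vertex $v$,
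\begin{equation}\label{eq:half}
\EE\,\tau(T_0)=\tfrac12\,\EE\,M(\{v\}).
\end{equation}
This is trivial if $|V|=1$. Otherwise choose $u\neq v$, and let $G'$ be obtained by identifying $u$
with $v$ and deleting loops. Adding the parities at $u$ and $v$ turns $T_0$ into a uniform even
set $T_0'$ of $G'$. The minimal weight of a $T_0'$-join of $G'$ is
$$
\tau'=\min\big(\tau(T_0),\ \tau(T_0\sd\{u,v\})\big).
$$
The two arguments have the same mean. Hence, by~\eqref{eq:Db},
$$
\EE\,\tau(T_0)-\EE\,\tau'=\tfrac12\EE D=\tfrac12\EE\,b=\tfrac12\big(\EE M(\{v\})-\EE M(\{u,v\})\big).
$$
As $M(\{u,v\})$ is the minimal weight of an arborescence of $G'$ rooted at the merged vertex,
\eqref{eq:half} follows by induction on $|V|$. With~\eqref{eq:dual} and
Proposition~\ref{prop:CLE}, it gives the first formula.

Now let the arc weights be independent exponential variables of mean one. We show by induction on
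$|C|$ that, given that $C$ is a cluster, the weights of the arcs leaving $C$ at its creation are again
independent exponential variables of mean one. If this holds for $C$, then $L(C)$ has conditional mean
$1/e(C,V\setminus C)$ and the exit arc is uniform. By lack of memory, the other leaving arcs have
independent exponential weights after the subtraction, whatever the exit arc. Disjoint sets depend on
disjoint families of arcs, so the property passes to the union of a cycle of clusters.

It follows that $e(C,V\setminus C)\ell(C)$ is the probability that $C$ is a cluster. It also follows that
$\ell(C)$ is the probability that $C$ is a cluster with a prescribed exit arc. A set with at least two
elements is a cluster exactly when it is the union of a cycle $(C_1,\dots,C_m)$ of clusters, the exit arc
of each ending in the next. This cycle is unique up to its $m$ rotations. By independence we
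get~\eqref{eq:rec}.
\end{proof}

\begin{rem}
Identity~\eqref{eq:half} can be checked by hand on the complete graph with four vertices and unit
rates. The mean distance between two vertices is $\frac{11}{18}$. For $T_0=V$ the best of the three perfect
matchings has mean weight $\frac{26}{27}$. Each of the four stars beats it with probability
$\frac1{27}$, these events are disjoint, and the mean gain is then $\frac13$. Thus
$$
\EE\,\tau(T_0)=\tfrac18\Big(6\cdot\tfrac{11}{18}+\tfrac{26}{27}-\tfrac4{81}\Big)=\tfrac{371}{648}.
$$
On the other side~\eqref{eq:rec} gives $\ell(C)=\frac13,\frac1{36},\frac5{81}$ for $|C|=1,2,3$, so
that $\EE M(\{v\})=1+\frac1{12}+\frac5{81}=\frac{371}{324}$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $E_n$ be the mean ground-state energy of a box of $n\times n$ spins. If a polyomino $C$ occupies
$c(C)$ columns and $r(C)$ rows, it has $(n-c(C))_+(n-r(C))_+$ translates in the box. By
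Theorem~\ref{thm:energy},
$$
E_n=-2n(n-1)\mu+\sum_{C\in\mathcal{P}}\ell(C)\,(n-c(C))_+\,(n-r(C))_+ .
$$
Divide by $n^2$ and use monotone convergence. This gives the formula for $e_\infty$, and the series is
finite because $E_n\leq0$.

Tile a box of side $jn$ by $j^2$ boxes of side $n$, and take a ground state in each. The couplings
between different boxes are centred and independent of these ground states. So $E_{jn}\leq j^2E_n$, and
$n^2e_\infty\leq E_n$. This inequality reads
$$
\sum_{C\in\mathcal{P}}\ell(C)\Big(n^2-(n-c(C))_+(n-r(C))_+\Big)\leq2\mu n .
$$
Dividing by $n$ and applying Fatou's lemma, we get $\sum_C\ell(C)\big(c(C)+r(C)\big)\leq2\mu$. The
bound on the remainder follows, since $c(C)+r(C)\geq2\sqrt{|C|}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
We use Theorem~\ref{thm:wall}, with the same arc weights for both rectangles. The sum of $L(C)$ over
$u\in C\subseteq\Omega$ increases with $\Omega$, which proves the first claim.

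Let $v$ be the outer face of $\Omega'$, and let $S$ consist of $v$ and the squares of $\Omega'$ outside
$\Omega$. The branch for $\Omega$ is the path from $u$ in the minimal $S$-forest. Suppose that it equals
$\eta$. By Proposition~\ref{prop:CLE} it runs through disjoint clusters $C_1,\dots,C_j$, the exit arc of each
ending in the next, and that of $C_j$ ending at $v$. Any two clusters are nested or disjoint, and a cluster
strictly containing $C_i$ contains the head of its exit arc. By backward induction on $i$, such a cluster contains
$v$. So the $C_i$ are also maximal among the clusters that avoid $v$. By Proposition~\ref{prop:CLE}
again, the branch for $\Omega'$ equals $\eta$.
\end{proof}

\section{A comment on nonplanar graphs and other couplings}

Proposition~\ref{prop:main} and the identities~\eqref{eq:Db} and~\eqref{eq:half} hold on every finite
connected graph. They apply, for instance, to minimal joins with uniformly random terminals in a box of
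$\mathbb{Z}^d$ or in a complete graph. They say nothing about the spin glass in dimension three or more,
where~\eqref{eq:dual} is not available. Each assumption on the couplings has a precise role. Symmetry makes
the set of frustrated faces uniform, so that a star has the same weight whatever its number of branches.
Unimodality is what allows the uniform splitting~\eqref{eq:split}. Couplings equal to $\pm1$ and couplings
with a ferromagnetic bias are therefore not covered. Finally, our proof of Proposition~\ref{prop:main} is
algebraic. For fixed $(R_e)$ that statement compares volumes of finite unions of polytopes, and it would be
interesting to explain it by an explicit piecewise linear bijection.

\end{document}
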